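\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\tP}{\widetilde{P}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\cj}{\mathsf{c}}
\DeclareMathOperator{\hgt}{ht}

\begin{document}

\title[Polynomial values at primes with digit restrictions]{Polynomial values at integers and primes with arbitrary digit restrictions}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $P\in\Z[x]$ have degree $d\geq 2$. Cut the $q$-ary expansion of $P(n)$ into a large but bounded number of blocks, and apply an arbitrary bounded function to each block. We prove an asymptotic formula, with a power saving, for the sum of the product of these functions over the integers $n\leq N$ and over the primes $n\leq N$. It follows that there is $c=c(d)>0$ such that, for every prime power $q$ and every set $\cD$ of at least $q^{1-c}$ digits containing $0$ and $1$, infinitely many primes $p$ have all the digits of $p^d$ in $\cD$. The formula also contains the solution of Gelfond's problem on the sum of digits of polynomial values, for every base and degree, at integers and at primes.
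\end{abstract}

\maketitle

\section{Introduction}

Let $q\geq 2$ be an integer and let $P\in\Z[x]$ be a polynomial of degree $d\geq 2$ with $P(\mathbb{N})\subset\mathbb{N}$. One expects the $q$-ary digits of $P(n)$ to behave like random digits, apart from what is forced by congruences and by the size of $P(n)$. The classical test case goes back to Gelfond~\cite{Ge}, who asked for the distribution modulo $m$ of the sum of digits $s_q(P(n))$.

Mauduit and Rivat~\cite{MR} settled the case of squares. Spiegelhofer~\cite{Sp2} treated cubes for $q=m=2$, and Drmota and Rivat~\cite{DR} treated squares of primes. For general $P$, equidistribution is known when $q$ is large in terms of $d$; see~\cite{DMR} for prime $q$ and~\cite{DMuR} for arbitrary $q$. In small bases there are the lower bound of Dartyge and Tenenbaum~\cite{DT} and the following improvement~\cite{St}.

\begin{theo}[Stoll (2012)]
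If $d\geq 3$ and $(m,q-1)=1$, then for every $g\in\Z$ and all large $N$,
$$\#\{n<N:\ s_q(P(n))\equiv g \bmod m\}\gg_{q,m,P} N^{4/(3d+1)}.$$
\end{theo}

A more demanding test is provided by the sparse sets studied by Erd\H{o}s, Mauduit and S\'ark\"ozy~\cite{EMS}. For $\cD\subset\{0,\ldots,q-1\}$ put
$$\cC_K=\Big\{\sum_{0\leq i<K}\varepsilon_iq^i:\ \varepsilon_i\in\cD\Big\}.$$
Maynard~\cite{Ma} counted the polynomial values in $\cC_K$ when one digit is missing.

\begin{theo}[Maynard (2022)]
If $q>\exp(\exp(2d))$ and $|\cD|=q-1$, then there is a constant $\mathfrak{S}\geq 0$, given by local densities, such that
$$\#\{n\geq 1:\ P(n)\in\cC_K\}=(\mathfrak{S}+o(1))\,q^{K/d}\,(|\cD|/q)^K\qquad(K\to\infty).$$
\end{theo}

Maynard notes that one may also remove up to $q^{1/(d2^d)-\varepsilon}$ arbitrary digits, or a long run of consecutive digits. His argument, like those of~\cite{DMR,DMuR}, needs a digital function whose Fourier transform has a very small $L^1$ norm. For a typical set of $q/2$ digits in a large base, this norm is far too large to be offset by any bound for Weyl sums.

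Here we remove the hypothesis on the Fourier transform, and we allow $n$ to be prime. Call an integer $q$ \emph{$t$-balanced} if $p^v\geq q^{1/t}$ whenever $p^v\,\|\,q$ and $v\geq1$. Prime powers are $1$-balanced, all powers of $10$ are $4$-balanced, and every $q$ is $t$-balanced for some $t$. Write $\Z_q$ for the ring of $q$-adic integers.

\begin{theo}\label{missing}
For all $d\geq 2$ and $t\geq 1$ there is $c_1=c_1(d,t)>0$ with the following property. Let $q$ be $t$-balanced, and let $\cD$ be any set of digits with $|\cD|\geq q^{1-c_1}$ and $\gcd(\cD-\cD)=1$. Suppose that for some $n_0\in\Z_q$ all digits of $P(n_0)$ lie in $\cD$ and $P'(n_0)$ is not a zero divisor. Then for all large $K$,
$$\#\{n\geq 1:\ P(n)\in\cC_K\}\gg_{q,P} q^{K/d}\,(|\cD|/q)^K.$$
If moreover $n_0$ is a unit, then
$$\#\{p \text{ prime}:\ P(p)\in\cC_K\}\gg_{q,P} K^{-1}q^{K/d}\,(|\cD|/q)^K.$$
\end{theo}

These are the expected orders of magnitude, and the proof gives the asymptotic relation~(\ref{asymp}). For $P(x)=x^d$ the arithmetic conditions hold as soon as $0,1\in\cD$. We also answer Gelfond's question.

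\begin{theo}\label{gelfond}
Let $q,m\geq 2$ with $(m,q-1)=1$. There is $c_2=c_2(q,m,d)>0$ such that for every $g\in\Z$,
\begin{align*}
\#\{n\leq N:\ s_q(P(n))\equiv g \bmod m\}&=N/m+O_{q,m,P}(N^{1-c_2}),\\
\#\{p\leq N:\ s_q(P(p))\equiv g \bmod m\}&=\pi(N)/m+O_{q,m,P}(N^{1-c_2}).
\end{align*}
\end{theo}

Both results come from one formula. We regard a long block of $q$-ary digits as a single digit in a large base $Q$. Put $X=Q^J$ and $x_j=\lfloor x/Q^{j-1}\rfloor \bmod Q$. A \emph{product function} is an $X$-periodic function
$$F(x)=g_1(x_1)\cdots g_J(x_J),$$
where $g_1,\ldots,g_J:\{0,\ldots,Q-1\}\to\mathbb{C}$ are arbitrary functions with $|g_j|\leq 1$. Given a power $T$ of $Q$, let $\cF$ be the set of fractions $a/b\in[0,1)$ with $b\leq T$ and $(b,Q)=1$. With $e(x)=e^{2\pi ix}$, and $\E$ denoting an average, define
$$F^\sharp(x)=\sum_{\theta\in\cF}\ \E_{0\leq z<X/T^2}\,F(x+Tz)\,e(-\theta z).$$
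This is the major arc part of $F$. It records only how $F$ is distributed near $x$ in residue classes to moduli at most $T^2$. Our main result says that polynomial values detect nothing else.

\begin{theo}\label{mtheo}
Let $d\geq 2$, $t\geq 1$ and $\ell\geq 12$ be integers. There are a multiple $J$ of $\ell$ and a constant $c>0$, depending only on $d,t,\ell$, with the following property. Let $Q$ be $t$-balanced with $N^{d-c}\leq Q^J\leq N^{d+c}$, and let $T=Q^{J/\ell}$. Let $w$ be the constant $1$ or the von Mangoldt function $\Lambda$. Then, uniformly over all product functions $F$,
$$\sum_{n\leq N}w(n)F(P(n))=\sum_{n\leq N}w(n)F^\sharp(P(n))+O_{P,t,\ell}(N^{1-c}).$$
\end{theo}

The formula extends, with $c/2$ in place of $c$, to every property that an automaton with at most $N^{c/(2J)}$ states can check in one pass over the digits, even if its transitions depend on the position. It suffices to sum over the states at the ends of the blocks.

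The proof has two main steps. First we eliminate all digits but one by the Cauchy--Schwarz inequality, and obtain a Gowers norm of the remaining factor. For linear polynomials this is the method of Spiegelhofer~\cite{Sp1}, which builds on~\cite{MR}. In higher degree the cross terms between the shifts impose too many conditions. We make most of these conditions coincide, by placing the shifts along a set of Haight and Ruzsa with many differences and few sums.

Secondly we lower the order of the Gowers norm to $2$. Here we use shifts by widely spaced powers of the base, in the spirit of~\cite{St}, together with a lemma of Castro-Silva~\cite{CS}. The strategy of lowering the order through dual functions is due to Peluse~\cite{Pe}. The resulting constants are very small, whereas a density heuristic suggests a threshold near $c_1=1/d$ in Theorem~\ref{missing}. We also do not remove their dependence on $t$.

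\section{Proof of Theorem~\ref{mtheo}}

Write $\T=\mathbb{R}/\Z$, let $\|x\|$ be the distance from $x$ to $\Z$, and let $\cj$ be complex conjugation. The Fej\'er kernel $K_H$ has Fourier coefficients $\max(1-|\mu|/H,0)$. For $s\geq 2$ the Gowers norm of a function $G$ on $\T$ is given by
$$\|G\|_{U^s}^{2^s}=\int_{\T^{s+1}}\prod_{\omega\in\{0,1\}^s}\cj^{|\omega|}G(x+\omega\cdot h)\,dx\,dh.$$
We use the Gowers--Cauchy--Schwarz inequality, the identity $\|G\|_{U^2}^4=\sum_\mu|\widehat G(\mu)|^4$, and the box inequality; see~\cite[Appendix B]{GT1}. The last of these states that if $u_1,\ldots,u_m$ are independent, and $\Pi(u)$ is a product of $1$-bounded functions each of which omits one of the variables, then
\begin{equation}\label{box}
|\E_u f(u)\Pi(u)|^{2^m}\leq \E_{u,u'}\prod_{\omega\in\{0,1\}^m}\cj^{|\omega|}f(u^\omega).
\end{equation}
Here $u^\omega$ has the coordinate $u_\iota$ if $\omega_\iota=0$ and $u'_\iota$ if $\omega_\iota=1$.

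For $\theta\in\T$ and $Y\geq 1$ define the height $\hgt_Y(\theta)=\min_{b\geq 1}\max(b,Y\|b\theta\|)$. Then $\hgt_Y(\theta)\leq|a|\hgt_Y(a\theta)$ for integers $a\neq 0$, and
\begin{equation}\label{size}
B/Y\leq|\theta|\leq 1/B\quad\Longrightarrow\quad\hgt_Y(\theta)\geq B/2.
\end{equation}
We quote two results. The first is Weyl's inequality in several variables, which is the case $G/\Gamma=\T$ of~\cite[Theorem 8.6]{GT2}, as corrected in the erratum. The second is due to Haight~\cite{Ha} and Ruzsa~\cite{Ru}.

\begin{lem}\label{weyl}
There is $\sigma=\sigma(d)\in(0,1]$ with the following property. Let $\varphi$ be a real polynomial of degree at most $2d$ in at most six variables, and let $\varphi_\kappa$ be the coefficient of a nonconstant monomial $x^\kappa$. Then
$$\big|\E_{x\in\prod_l[1,L_l]}\,e(\varphi(x))\big|\ll_d\hgt_{L^\kappa}(\varphi_\kappa)^{-\sigma}+(\min_l L_l)^{-\sigma}.$$
\end{lem}

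\begin{lem}\label{HR}
For every $r\geq 1$ and $\varepsilon>0$ there are $M\geq 1$ and $A\subset\Z/M\Z$ such that $A-A=\Z/M\Z$, while the $r$-fold sumset $rA$ has at most $\varepsilon M$ elements.
\end{lem}

Call a continuous function $D$ on $\T$ \emph{$(s,L)$-split} if $D(t_1+\cdots+t_L)$ is, identically on $\T^L$, an average of products of $1$-bounded functions each of which involves at most $s$ of the variables. This property survives translation and convolution with $K_H$. The next lemma is a form of a theorem of Castro-Silva~\cite{CS}, and we include a proof.

\begin{lem}\label{split}
Let $L\geq s\geq 1$. If $f$ is continuous, $|f|\leq 1$ and $\|f\|_{U^{s+1}}\geq\delta$, then $|\int fD|\geq\delta^{O_{s,L}(1)}$ for some $(s,L)$-split function $D$.
\end{lem}

\begin{proof}
For $L=s$ take $D=\bar f$. Assume the lemma for $L$. Write $\|f\|_{U^{s+1}}^{2^{s+1}}=\int\prod_\omega f_\omega(x+\omega\cdot h)$ with $f_{\mathbf 1}=f$, where $\mathbf 1=(1,\ldots,1)$.

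As a function of one factor $f_\omega$, this integral has the form $\int f_\omega E$, with $E$ continuous and $1$-bounded. Its modulus is at most $\|E\|_2$. Putting $\bar E$ in place of $f_\omega$ shows that $\|E\|_2^2\leq\|E\|_{U^{s+1}}$. By induction we may therefore replace $f_\omega$ by an $(s,L)$-split function $D_\omega$, and the modulus of the integral remains at least $\delta^{O(1)}$. Do this for each $\omega\neq\mathbf 1$ in turn, and then fix a suitable $x$.

Divide $t_1,\ldots,t_{L+1}$ into $s+1$ nonempty groups, with sums $h_1,\ldots,h_{s+1}$. Every factor of $\Pi(t)=\prod_{\omega\neq\mathbf 1}D_\omega(x+\omega\cdot h)$ involves at most $L$ variables. Thus $\Pi$ is an average of products of $1$-bounded functions of at most $s$ variables. Let $D(\xi)$ be the mean of $\Pi(t)$ subject to $x+\sum t_i=\xi$. Then $|\int fD|\geq\delta^{O(1)}$. Also $D(\sum t_i)$ is the mean of $\Pi(t+y)$ subject to $\sum y_i=-x$, so $D$ is $(s,L+1)$-split.
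\end{proof}

We treat ordinary and bilinear sums together. Fix $k\in\{1,2\}$, $\eta\in(0,1]$ and $J$. Until the end of the proof of Proposition~\ref{delta}, the parameter $N$ tends to infinity along a sequence, and all other data may depend on $N$. We assume that
\begin{equation}\label{setup}
N=N_1\cdots N_k,\qquad N_l\geq N^\eta,\qquad X=Q^J=N^{d+o(1)},
\end{equation}
and that $P\in\Z[x]$ has degree $d$ and coefficients of size at most $N^{o(1)}$. The variable $n$ runs over the integer points of $\prod_l[1,N_l]$, and $\tP(n)=P(n_1\cdots n_k)$. For $k=1$ we put $\alpha(n)=1$. For $k=2$ we put $\alpha(n)=\alpha_1(n_1)\alpha_2(n_2)$, where $\alpha_1,\alpha_2$ are arbitrary $1$-bounded functions on $\Z$.

We write $a\lessapprox b$ for $|a|\leq N^{o(1)}b$, and we call a quantity \emph{large} if its modulus is at least $N^{-o(1)}$. The letter $V$ denotes a square integer of size $N^{o(1)}$. It is chosen afresh at each use, big enough in terms of the quantities of size $N^{o(1)}$ fixed before it.

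Lemma~\ref{weyl}, preceded by~(\ref{box}) if $k=2$, gives
\begin{equation}\label{weyl2}
\E_n\,\alpha(n)e(\xi\tP(n))\lessapprox\hgt_X(\xi)^{-\sigma/4}+N^{-\sigma\eta/4}.
\end{equation}
If $C\leq j\leq J-C$, with $C$ big enough in terms of $d$ and $\eta$, then by~(\ref{size}) this average is at most $Q^{-3}$ for $\xi=\mu/Q^j$ and $0<|\mu|\leq Q^2$. Hence
\begin{equation}\label{flat}
\E_n\,K_H(\tP(n)/Q^j-x)\leq 2\qquad(x\in\T,\ H\leq Q^2,\ C\leq j\leq J-C).
\end{equation}
All constants $C$ below are at least this big.

For a multi-index $i\leq\bd=(d,\ldots,d)$ put $\tP_i=\partial^i\tP/i!$. The coefficient of $n^{\bd-i}$ in $\tP_i$ is a nonzero integer $\lessapprox 1$, and every monomial of $\tP_i$ divides $n^{\bd-i}$.

A function on $\T$ is \emph{admissible} if it is a $1$-bounded trigonometric polynomial of degree $\lessapprox Q$. By Bernstein's inequality its derivative is then $\lessapprox Q$. For admissible $G_1,\ldots,G_J$ put
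$$\cL=\E_n\,\alpha(n)\prod_{j=1}^JG_j\big(\tP(n)/Q^j\big).$$
Let $\mathcal{P}(s,C)$ be the following assertion: for every $J$, if $\cL$ is large, then $\|G_j\|_{U^s}$ is large for all $C\leq j\leq J-C$.

\begin{prop}\label{control}
There are $s_0\geq 2$ and $C$, depending only on $d$ and $\eta$, such that $\mathcal{P}(s_0,C)$ holds.
\end{prop}

\begin{proof}
Suppose that $\delta=|\cL|$ is large and that $C\leq j\leq J-C$.

\emph{Step 1: the positions.} Put $\sigma_1=\sigma/(2(d+1)^2)$, and define $\varepsilon$ by $1400(d+1)^2\varepsilon=\sigma_1\eta/(4d)$. Apply Lemma~\ref{HR} with $r=2d$. After a translation we may regard $A$ as a subset of $[0,M)$ containing $0$. The constant $C$ will be big in terms of $M$, $d$ and $\eta$. For $\tau\in\Z$ put
$$Z=\tau-A+M\Z,\qquad W=\tau-2dA+M\Z.$$
Then $Z+A=\Z$, and $W$ has density at most $\varepsilon$. By the Hardy--Littlewood maximal inequality, the integers $x$ that violate
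\begin{equation}\label{maximal}
|W\cap[x-\lambda,x+\lambda]|\leq 100\,\varepsilon\lambda\qquad(\lambda=1,2,\ldots)
\end{equation}
have density less than $1/2$. We can therefore choose $\tau$ so that~(\ref{maximal}) holds for all $x\equiv 0$ and all $x\equiv J \bmod M$.

Let $A'=A\cup\{2M\}$ and $s=|A'|$. For each $j'\in[1,J]$ with $j'\neq j$ we select $a(j')\in A'$ such that
\begin{equation}\label{avoid}
j'-a(j')\notin j-A'.
\end{equation}
To do so, take $a\in A$ with $j'-a\in Z$, and put $a(j')=a$ if this satisfies~(\ref{avoid}). Otherwise $j'=j+a-a'$ with $a'\in A'$ and $a'\neq a$, and we put $a(j')=2M$. Then~(\ref{avoid}) holds, because $a+a''=a'+2M$ has no solution $a''\in A'$. Set
$$Z'=\{j'-a(j'):\ j'\neq j\},\qquad W'=\big(Z'\cup(j-A')\big)-(2d-1)A'.$$
Every element of $W'\setminus W$ lies within $O_{M,d}(1)$ of $j$.

\emph{Step 2: equidistribution at these positions.} Let $r$ run over $\prod_l[1,N_lQ^{-3M}]$. The sides of this box exceed $Q^{\eta J/(2d)}$, since $J\geq 2C$. Put $y_i(n,r)=\tP_i(n)r^i$ and $J_i=J-3M|i|$. With products of vectors taken coordinatewise, we have
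\begin{equation}\label{taylor}
\tP(n+rh)=\sum_{i\leq\bd}y_i(n,r)h^i,\qquad y_i(n,r)\lessapprox Q^{J_i}.
\end{equation}

Let $\cZ$ be the set of pairs $(i,z)$ with $1\leq z\leq J_i+1$ such that either $|i|=1$ and $z\in Z'$, or $|i|\geq 2$ and $z\in W'$. Let $i(a)$ be the first unit vector of $\Z^k$ for $a\in A$, and the $k$-th unit vector for $a=2M$. Let $\cZ^+$ consist of $\cZ$, the pair $(0,j)$ and the $s$ pairs $(i(a),j-a)$. By~(\ref{avoid}) the added pairs do not belong to $\cZ$. Every position $z$ occurring in $\cZ^+$ lies in $W'$.

Let $H=QV$, and let $\Theta$ be the set of vectors $\theta=(\theta_i)$ of the form
\begin{equation}\label{theta}
\theta_i=\sum_{z:\,(i,z)\in\cZ^+}\mu_{i,z}Q^{-z}\bmod 1,\qquad \mu_{i,z}\in\Z,\quad|\mu_{i,z}|\leq 2H.
\end{equation}
Let $\mathcal{S}$ be the span of the functions $y\mapsto e(\theta\cdot y)$ with $\theta\in\Theta$. Write $\E_y$ for the average over independent uniform residues $y_i \bmod Q^{J+1}$. We claim that every $\Phi\in\mathcal{S}$ satisfies
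\begin{equation}\label{equi1}
\E_{n,r}\Phi(y(n,r))=\E_y\Phi+O(Q^{-2}\,\E_y|\Phi|).
\end{equation}
If $\Phi$ does not depend on $y_0$, we claim also that for integers $0\leq h_l\leq Q^{3M}$,
\begin{equation}\label{equi2}
\E_n\big|\E_r\Phi(y(n-rh,r))-\E_y\Phi\big|\ll Q^{-2}\,\E_y|\Phi|.
\end{equation}

Put $\hgt(\theta)=\max_i\hgt_{Q^{J_i}}(\theta_i)$. For $\Phi(y)=e(\theta\cdot y)$ with $\theta\neq 0$, both left-hand sides are
\begin{equation}\label{single}
\lessapprox\hgt(\theta)^{-\sigma_1}+Q^{-\sigma_1\eta J/(2d)}.
\end{equation}
For~(\ref{equi1}) this is Lemma~\ref{weyl}, applied to the monomials $n^{\bd-i}r^i$. For~(\ref{equi2}), Taylor's formula gives $\theta\cdot y(n-rh,r)=\theta'\cdot y(n,r)$, where $\theta'_0=0$ and $\theta_i=\sum_{i'\leq i}\binom{i}{i'}h^{i-i'}\theta'_{i'}$. Since $h^{i-i'}\leq Q^{J_{i'}-J_i}$, we get $\hgt(\theta)\ll\hgt(\theta')^{(d+1)^2}$. Now apply the Cauchy--Schwarz inequality in $n$, and then Lemma~\ref{weyl} in the variables $n,r,r'$.

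The coefficients of a general $\Phi\in\mathcal{S}$ are at most $\E_y|\Phi|$, so it remains to sum~(\ref{single}) over $\Theta\setminus\{0\}$. Let $\lambda\geq 1$ be an integer. A component $\theta_i$ of height at most $Q^\lambda$ is determined by the $\mu_{i,z}$ with
\begin{equation}\label{ends}
z\leq 2\lambda+2\qquad\text{or}\qquad z\geq J_i-2\lambda.
\end{equation}
Indeed, suppose that two such components, with denominators $b,b'\leq Q^\lambda$ in the definition of the height, share these coefficients. Their difference $\gamma$ is a multiple of $Q^{2\lambda+1-J_i}$, and $|\gamma|\leq Q^{-2\lambda-1}$. Thus $|\gamma|\leq\|bb'\gamma\|\leq 2Q^{2\lambda-J_i}$, which forces $\gamma=0$.

By~(\ref{maximal}), at most $600\varepsilon\lambda$ elements of $W\cap[1,J_i+1]$ satisfy~(\ref{ends}). An element of $W'\setminus W$ can satisfy~(\ref{ends}) only if $\lambda\geq C/3$, and then $|W'\setminus W|\leq 100\varepsilon\lambda$. So there are at most $700\varepsilon\lambda$ relevant coefficients for each $i$, and each takes at most $Q^2$ values. It follows that at most $Q^{\sigma_1\eta\lambda/(4d)}$ vectors $\theta\in\Theta$ have height at most $Q^\lambda$. If $\lambda\leq 100/\sigma_1$, then $700\varepsilon\lambda<1$ and only $\theta=0$ occurs. As all heights are at most $Q^J$, the sum of~(\ref{single}) is
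$$\lessapprox\sum_{\lambda>100/\sigma_1}Q^{\sigma_1\lambda/8-\sigma_1(\lambda-1)}+Q^{-\sigma_1\eta J/(4d)}\ll Q^{-3}.$$
This proves both claims.

\emph{Step 3: a weight.} Let $\nu(y)$ be the multiple of $\prod_{(i,z)\in\cZ}K_H(y_i/Q^z)$ that has $\E_y\nu=1$. We give the pair $(n,r)$ the weight $\nu(y(n,r))$. The total mass is $1+O(Q^{-2})$ by~(\ref{equi1}).

For $1\leq\mu\leq H/2$, each Fourier coefficient of $K_H(x)(1-\cos 2\pi\mu x)$ is at most $2\mu/H$ times the corresponding coefficient of $K_H$. The other factors of $\nu$ have nonnegative coefficients. Hence for $(i,z)\in\cZ$,
$$\E_y\,\nu(y)\big(1-\cos(2\pi\mu y_i/Q^z)\big)\leq 2\mu/H.$$
Average over $\mu\leq Q\sqrt V$ and use~(\ref{equi1}). We find that, outside a set of pairs $(n,r)$ of mass $O(V^{-1/2})$,
\begin{equation}\label{small}
\|y_i(n,r)/Q^z\|\leq 1/(Q\sqrt V)\qquad\text{for all }(i,z)\in\cZ.
\end{equation}
The same inequality is automatic for $z\leq 0$ and for $z\geq J_i+2$.

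\emph{Step 4: eliminating the other digits.} Put $\delta_1=(\delta/2)^{2^s}$ and $U=\lceil 2s/\delta_1\rceil$. These do not depend on $V$, which we choose after them. For $u\in[1,U]^{A'}$ let
$$h(u)=\sum_{a\in A'}u_aQ^a\,i(a)\in\Z^k.$$
Then $r_lh_l(u)\leq N_lQ^{-1/2}$. By~(\ref{equi2}), for fixed $u$ the weighted distribution of $n+rh(u)$ is within $O(Q^{-1/2})$ of the uniform distribution on $\prod_l[1,N_l]$ in total variation. We may therefore replace $n$ by $n+rh(u)$ in $\cL$, and average over $u$ and over the weighted pairs $(n,r)$.

Fix a pair satisfying~(\ref{small}), and expand $\tP(n+rh(u))/Q^{j'}$ by~(\ref{taylor}), where $j'\neq j$. A term containing $u_{a(j')}$ is $y_i/Q^z$ times an integer of size $O(U^{2d})$, with $z\in Z'-(|i|-1)A'$. By~(\ref{small}), the factor $G_{j'}$ is therefore independent of $u_{a(j')}$, up to an error $o(\delta)$. In the same way, the terms with $|i|\geq 2$ can be dropped from the argument of $G_j$. What remains of that argument is $\xi+\sum_au_a\zeta_a$, where
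$$\xi=y_0/Q^j,\qquad \zeta_a=y_{i(a)}/Q^{j-a}.$$
If $k=2$, the factor $\alpha_1$ omits $u_{2M}$ and the factor $\alpha_2$ omits $u_0$. Now~(\ref{box}), H\"older's inequality and~(\ref{equi1}) give
$$\E_y\,\nu(y)\,\E_{u,u'}\prod_{\omega}\cj^{|\omega|}G_j\Big(\xi+\sum_au^\omega_a\zeta_a\Big)\geq\delta_1.$$

Here $\xi$ is independent of the other variables. Since $Q^j>H$, its average may be replaced by an integral over $\T$. Put $\Psi(x)=\int\prod_\omega\cj^{|\omega|}G_j(\xi+\omega\cdot x)\,d\xi$ for $x\in\T^{A'}$. The pairs with $u_a=u'_a$ for some $a$ contribute at most $\delta_1/2$. Hence there are nonzero integers $v_a$, with $|v_a|<U$, such that the function $\Xi(\zeta)=|\Psi((v_a\zeta_a)_a)|^2$ satisfies $\E_y\,\nu\,\Xi\geq\delta_1^2/4$.

The function $\Xi$ is a nonnegative trigonometric polynomial of degree at most $H$. Its coefficients are bounded by $\int\Xi=\|G_j\|_{U^{s+1}}^{2^{s+1}}$. A frequency of $\Xi$ contributes to $\E_y\,\nu\,\Xi$ only if it extends to a vector $(\mu_{i,z})$, with entries at most $H$ in modulus, that gives $\theta=0$ in~(\ref{theta}). In such a vector each $\mu_{i,z}$ is determined modulo $Q$ by the entries with larger $z$. There are thus at most $(2V+1)^{|\cZ^+|}\lessapprox 1$ such vectors. So $\|G_j\|_{U^{s+1}}$ is large, and we take $s_0=s+1$.
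\end{proof}

The next proposition lowers the order of the norm. We use shifts along which the chosen digit has higher degree than all the others.

\begin{prop}\label{lower}
If $s\geq 2$, then $\mathcal{P}(s+1,C)$ implies $\mathcal{P}(s,C')$ for some $C'$ depending only on $s,C,d,\eta$.
\end{prop}

\begin{proof}
Suppose that $\cL$ is large and that $C'\leq j\leq J-C'$. Take $m=skd$ variables $u_1,\ldots,u_m$, divided into $s$ groups $S_1,\ldots,S_s$. Give each variable a type $l\in\{1,\ldots,k\}$, so that every group has $d$ variables of each type. For a monomial $u^\kappa$, let the multi-index $i(\kappa)$ record its degree in the variables of each type. We consider only those $\kappa$ with $i(\kappa)\leq\bd$. Let $L$ be their number, and call $\kappa$ \emph{top} if $i(\kappa)=\bd$.

\emph{Step 1: making the other factors split.} Let $C\leq j'\leq J-C$ with $j'\neq j$. With $H=QV$ we have $\|G_{j'}-G_{j'}*K_H\|_\infty\leq|\cL|/2$. If $G_{j'}$ is replaced by $f*K_H$, then $\cL$ becomes $\int fE$, where $E$ is a trigonometric polynomial and $|E|\leq 2$ by~(\ref{flat}). The choice $f=G_{j'}$ shows that $\|E\|_2$ is large. The choice $f=\bar E/2$, together with $\mathcal{P}(s+1,C)$, then shows that $\|E\|_{U^{s+1}}$ is large.

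By Lemma~\ref{split}, $\int ED$ is large for some $(s,L)$-split $D$. We replace $G_{j'}$ by the admissible function $D*K_H$. After doing this for each $j'$ in turn, we may assume that all these $G_{j'}$ are $(s,L)$-split and that $\delta=|\cL|$ is still large.

\emph{Step 2: the shifts.} In the rest of the proof, terms $O(1)$ in exponents depend only on $s$ and $d$. Write $N_l=Q^{\nu_l}$ and $b_l=\lfloor\nu_lj/J\rfloor$, so that $\bd\cdot b=j+O(1)$. Let $C_1$ be big in terms of $s,C,d$. Since $\nu_l/J\geq\eta/(2d)$, we can choose $C'$ so that $C_1\leq b_l\leq\nu_l-C_1$.

To each variable $u_\iota$ of type $l$ we attach an integer $a_\iota=b_l+O(1)$ such that:
\begin{itemize}
\item[(a)] $\sum_{\iota\in S_\lambda}a_\iota=j-1$ for $\lambda=1,\ldots,s$;
\item[(b)] $|\kappa\cdot a-\kappa'\cdot a|\geq 4$ whenever $\kappa\neq\kappa'$ and $i(\kappa)=i(\kappa')$, unless both $\kappa$ and $\kappa'$ are among the indicator vectors $1_{S_\lambda}$.
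\end{itemize}
To see that this is possible, suppose that $(\kappa-\kappa')\cdot a$ is constant on the affine lattice defined by (a). Then $\kappa-\kappa'=\sum_\lambda c_\lambda1_{S_\lambda}$, with integers $c_\lambda$ that have sum zero and are not all zero. Some $c_\lambda$ is positive, so $\kappa\geq 1_{S_\lambda}$ and hence $\kappa=1_{S_\lambda}$. The same reasoning applies to $\kappa'$. Thus (b) excludes only finitely many hyperplanes of the lattice. The offsets $a_\iota-b_l$ can be taken bounded, because their choice depends only on $j-\bd\cdot b$.

Let $U=\lfloor(Q/V)^{1/(kd)}\rfloor$. For $u\in[1,U]^m$ let $h_l(u)$ be the sum of $u_\iota Q^{a_\iota}$ over the variables of type $l$. Replacing $n$ by $n+h(u)$ changes $\cL$ by $O(1/Q)$. We have
\begin{equation}\label{expand}
\tP(n+h(u))=\sum_\kappa c_\kappa\,\tP_{i(\kappa)}(n)\,Q^{\kappa\cdot a}u^\kappa,
\end{equation}
where the $c_\kappa$ are bounded positive integers and $\tP_{\bd}$ is the leading coefficient of $P$.

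\emph{Step 3: eliminating the other digits.} Fix $n$. If $j'<C$, the factor $G_{j'}$ does not depend on $u$, since $Q^{j'}$ divides $h(u)$. If $j'>J-C$, it is constant up to $O(1/Q)$, since~(\ref{expand}) varies by $\lessapprox XQ^{-C_1+O(1)}$.

Now let $C\leq j'\leq J-C$, and divide~(\ref{expand}) by $Q^{j'}$. A top term with $\kappa\cdot a\geq j'$ is an integer. A top term with $\kappa\cdot a\leq j'-2$ is $O(|\tP_{\bd}|/(QV))$, and can be dropped from the argument of $G_{j'}$ at a cost $o(\delta)$. If $j'\neq j$, then by (a) and (b) at most one top term remains. Any $s$ of the remaining terms then involve at most
$$kd+(s-1)(kd-1)=m-s+1<m$$
variables. Since $G_{j'}$ is split, this factor is an average of products of $1$-bounded functions each of which omits a variable. If $k=2$, then $\alpha_1$ and $\alpha_2$ also omit a variable. For $j'=j$, the remaining top terms are exactly those with $\kappa=1_{S_\lambda}$.

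Hence~(\ref{box}) gives
\begin{equation}\label{cube}
\E_{u,u'}\E_n\prod_{\omega\in\{0,1\}^m}\cj^{|\omega|}G_j(\varphi_n(u^\omega))\geq(\delta/2)^{2^m},
\end{equation}
where
$$\varphi_n(u)=\sum_{\kappa\text{ not top}}\beta_\kappa u^\kappa+\frac{c_*}{Q}\sum_{\lambda=1}^s\prod_{\iota\in S_\lambda}u_\iota,\qquad \beta_\kappa=c_\kappa\tP_{i(\kappa)}(n)Q^{\kappa\cdot a-j},$$
and $c_*=(d!)^k\tP_{\bd}$.

\emph{Step 4: averaging over the lower terms.} For fixed $u,u'$, the product in~(\ref{cube}) is a $1$-bounded trigonometric polynomial in the $\beta_\kappa$, of degree at most $Q^2$ in each. A nonzero frequency $(\mu_\kappa)$ produces the phase $\sum_i\theta_i\tP_i(n)$, with
$$\theta_i=\sum_{i(\kappa)=i}\mu_\kappa c_\kappa Q^{\kappa\cdot a-j}.$$
Choose $i$ minimal among the $i(\kappa)$ with $\mu_\kappa\neq 0$. Then $i\neq\bd$, and the coefficient of $n^{\bd-i}$ in the phase is $\theta_i$ times a nonzero integer $\lessapprox 1$. By (b) we have $|\theta_i|=Q^{-(\bd-i)\cdot b+O(1)}$. By~(\ref{size}) and Lemma~\ref{weyl}, the exponential sum has mean at most $Q^{-\sigma C_1+O(1)}$. There are at most $(3Q^2)^L$ frequencies. So, at a cost $O(1/Q)$, we may take the $\beta_\kappa$ in~(\ref{cube}) to be independent and uniform on $\T$.

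We may also assume that $u_\iota\neq u'_\iota$ for all $\iota$, at a cost $O(1/U)$. Write $\omega^S=\prod_{\iota\in S}\omega_\iota$. Consider the group of functions $\gamma(\omega)=\sum_S\gamma_S\omega^S$, where $\gamma_S\in\T$ and $S$ runs over the sets with $i(1_S)\leq\bd$ and $1_S$ not top. The homomorphism sending $\beta$ to the function $\omega\mapsto\sum\beta_\kappa(u^\omega)^\kappa$ maps onto this group, because $(u^\omega)^{1_S}$ is $\omega^S\prod_{\iota\in S}(u'_\iota-u_\iota)$ plus terms of lower degree. It therefore preserves Haar measure. By translation invariance we conclude that
$$\E_z\E_\gamma\prod_\omega\cj^{|\omega|}G_j\Big(\gamma(\omega)+\sum_{\lambda=1}^sz_\lambda\omega^{S_\lambda}\Big)$$
is large, where $\gamma$ is Haar distributed and $z_\lambda=c_*Q^{-1}\prod_{\iota\in S_\lambda}(u'_\iota-u_\iota)$.

The $z_\lambda$ are independent and lie in $Q^{-1}\Z\cap(-\frac12,\frac12)$. By the divisor bound, each value has probability $\lessapprox 1/Q$. Add to each $z_\lambda$ an independent uniform element of $[0,1/(QV)]$. The average remains large, and now $z_\lambda$ has a density $\lessapprox 1$ on $\T$.

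Fix $\gamma$ and apply~(\ref{box}) on $\T^s$. Each factor with $\omega\neq\mathbf 1$ omits some $z_\lambda$. So does each of the densities, because $s\geq 2$. The remaining factor is $G_j(\gamma(\mathbf 1)+z_1+\cdots+z_s)$ or its conjugate. The average is therefore $\lessapprox\|G_j\|_{U^s}$, and this norm is large.
\end{proof}

We return to product functions. Write $\|\widehat g\|_\infty=\sup_{\theta\in\mathbb{R}}|\E_{0\leq u<Q}\,g(u)e(-\theta u)|$.

\begin{prop}\label{digit}
There is $C=C(d,\eta)$ with the following property. If $F$ is a product function, $v\in\Z$, and $\E_n\alpha(n)F(\tP(n)+v)$ is large, then $\|\widehat g_j\|_\infty$ is large for $C\leq j\leq J-C$.
\end{prop}

\begin{proof}
Propositions~\ref{control} and~\ref{lower} give $\mathcal{P}(2,C)$ for some $C=C(d,\eta)$. Define step functions on $\T$ by
$$G_j^0(x)=g_j\big(\lfloor Qx+(v+\tfrac12)Q^{1-j}\rfloor \bmod Q\big).$$
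Then $F(x+v)=\prod_jG_j^0(x/Q^j)$ for $x\in\Z$. The functions $G_j=G_j^0*K_{QV}$ are admissible. At the point $x/Q^j$ we have $G_j-G^0_j\ll V^{-1/2}$, unless $\|(x+v+\frac12)/Q^{j-1}\|\leq V^{-1/2}$.

This exception never occurs for $j=1$. For $2\leq j\leq J$, the discrepancy of $\tP(n)/Q^{j-1}$ modulo $1$ is bounded by a negative power of $N$, by~(\ref{size}), (\ref{weyl2}) and the Erd\H{o}s--Tur\'an inequality. So the exceptional $n$ have density $O(V^{-1/2})$, and $\cL$ is large. Hence $G_j$ has a large Fourier coefficient for $C\leq j\leq J-C$. Every such coefficient is at most $\|\widehat g_j\|_\infty$ in modulus.
\end{proof}

Next we record the structure of $F^\sharp$. Let $\ell\geq 12$ divide $J$, let $T=Q^{J/\ell}$, and let $I=\{j:\ J/\ell<j\leq 7J/\ell\}$. Put $y(x)=\lfloor x/T\rfloor \bmod T^6$. Write $F(x)=f(y(x))F_0(x)$, where $f$ collects the factors with $j\in I$, and set
$$F_\theta(x)=e(\theta y(x))F_0(x),\qquad \widehat f(\theta)=\E_{0\leq y<T^6}f(y)e(-\theta y).$$
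Each $F_\theta$ is a product function. As $z$ increases, $y(x+Tz)$ runs through complete cycles of length $T^6$, and $F_0(x+Tz)$ is constant on each cycle. Since $X\geq T^{12}$, this gives
\begin{equation}\label{factor}
\E_zF(x+Tz)e(-\theta z)=\widehat f(\theta)\,\E_zF_\theta(x+Tz)e(-\theta z)+O(T^{-4}),
\end{equation}
where $0\leq z<X/T^2$.

Dividing $I$ into three equal parts, we have $\widehat f(\theta)=\widehat f_0(\theta)\widehat f_1(T^2\theta)\widehat f_2(T^4\theta)$, with $1$-bounded functions $f_i$ on $[0,T^2)$. Multiplication by $T$ permutes $\cF$ modulo $1$, and the large sieve~\cite[Chapter 7]{IK} gives $\sum_{\theta\in\cF}|\widehat f_i(\theta)|^2\leq 2$. Use this for two of the three factors, and bound the third by its supremum. For every $j\in I$ we obtain
\begin{equation}\label{ell1}
\sum_{\theta\in\cF}|\widehat f(\theta)|\leq 2\|\widehat g_j\|_\infty\leq 2,\qquad F^\sharp(x)\ll\|\widehat g_j\|_\infty+T^{-2}.
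\end{equation}

\begin{prop}\label{delta}
Let $Q$ be $t$-balanced, and let $J$ be a multiple of $\ell$ that is big enough in terms of $d,t,\ell,\eta$. Then for product functions $F$ the quantity
$$\Delta(F)=\E_n\,\alpha(n)(F-F^\sharp)(\tP(n))$$
cannot be large.
\end{prop}

\begin{proof}
Take $C$ from Proposition~\ref{digit}, and let $C\leq j\leq J-C$. We first note that if $\Delta(F)$ is large, then so is $\|\widehat g_j\|_\infty$. If the contribution of $F$ is large, this is Proposition~\ref{digit}. Suppose instead that the contribution of $F^\sharp$ is large. For $j\in I$ we use~(\ref{ell1}). For $j\notin I$, (\ref{factor}) and~(\ref{ell1}) show that $\E_n\alpha(n)F_\theta(\tP(n)+Tz)$ is large for some $\theta$ and $z$. As $F_\theta$ still has the factor $g_j$, Proposition~\ref{digit} applies again.

Suppose now that $\Delta(F)$ is large. As a function of $g_j$ it has the form $\E_{u<Q}\,g_j(u)E(u)$. Here $E\ll 1$. Indeed, by~(\ref{flat}) with $H=Q$, the $j$-th digit of $\tP(n)+v$ takes any given value with probability $O(1/Q)$. Together with~(\ref{factor}) and~(\ref{ell1}), this gives $\Delta\ll 1/Q$ when $g_j$ is the indicator function of a point.

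The norm $\|E\|_2$ is large, so $\Delta$ is large for the choice $g_j=\bar E/\|E\|_\infty$. By the first paragraph, $\|\widehat E\|_\infty$ is large. Thus $\Delta$ remains large when $g_j$ is replaced by a suitable exponential $e(\theta_ju)$. We make this replacement for all $C\leq j\leq J-C$ in turn.

For $\mu\in\Z$ we have $e(\mu x_j/Q)=e(\mu x/Q^j)\,e(-\mu(x \bmod Q^{j-1})/Q^j)$. By summing geometric series, the Fourier coefficients of this function on $\Z/X\Z$ have $\ell^1$ norm $O(\log X)$. Expanding $g_j$ in the characters of $\Z/Q\Z$, we get the bound $O(\log^2X)$ for $g_j(x_j)$ if $g_j$ is an exponential, and $O(Q\log X)$ in general. Hence the coefficients of the new function $F$ have $\ell^1$ norm $\lessapprox Q^{2C}$. Since $\Delta$ is linear, we reach a contradiction once we show that
\begin{equation}\label{goal}
\Delta\big(x\mapsto e(\xi x)\big)\lessapprox Q^{-2C-1}\qquad\text{for all }\xi.
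\end{equation}

The left-hand side equals $(1-\rho(\xi))\,\E_n\alpha(n)e(\xi\tP(n))$, where
$$\rho(\xi)=\sum_{\theta\in\cF}\E_z\,e((T\xi-\theta)z).$$
The points of $\cF$ are $T^{-2}$-separated. So the terms other than the one with $\theta$ nearest to $T\xi$ contribute $O(T^{-6})$ in total, and $\rho\ll 1$.

Suppose that $\hgt_X(\xi)\leq T^{1/(2t)}$. Then $|\xi-a/b|\leq T^{1/2}/X$ for some $b\leq T^{1/(2t)}$. Since $T$ is $t$-balanced, the part of $b$ composed of primes dividing $Q$ divides $T$. Hence $Ta/b\in\cF$ modulo $1$, and $\rho(\xi)=1+O(T^{-1/2})$. For all other $\xi$ we use~(\ref{weyl2}). In both cases the left-hand side of~(\ref{goal}) is $\lessapprox T^{-\sigma/(8t)}+N^{-\sigma\eta/4}$. As $T=Q^{J/\ell}$ and $N=Q^{J/d+o(1)}$, this proves~(\ref{goal}) when $J$ is big enough.
\end{proof}

We can now deduce Theorem~\ref{mtheo}. For each $J$ allowed in Proposition~\ref{delta} there is $c'>0$ such that
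\begin{equation}\label{power}
\Delta(F)\ll N^{-c'}
\end{equation}
whenever $N=N_1\cdots N_k$, $N_l\geq N^\eta$, $N^{d-c'}\leq Q^J\leq N^{d+c'}$ and the coefficients of $P$ are at most $N^{c'}$ in modulus. Otherwise counterexamples with $c'\to 0$ and $N\to\infty$ would form a sequence satisfying~(\ref{setup}) along which $\Delta(F)$ is large. For $k=1$ and $\eta=1$ this proves the theorem for $w=1$, with some $J=J_0$ and some exponent $c'=c_0$. It also proves it for every multiple $J$ of $J_0$, with the same exponent. Indeed, passing to the base $Q^{J/J_0}$ preserves product functions and does not change $F^\sharp$.

\bigskip

Now let $w=\Lambda$. Put $\psi(n)=(F-F^\sharp)(P(n))$, which is bounded by~(\ref{ell1}), and put $\eta_0=c_0/(10d)$, where we assume $c_0\leq1$. We use Vaughan's identity~\cite[Chapter 13]{IK} with both parameters equal to $N^{\eta_0}$. We then apply partial summation and dyadic decomposition, and remove the condition $n_1n_2\leq N$ by Perron's formula. This bounds $\sum_{n\leq N}\Lambda(n)\psi(n)$ by $N^{o(1)}(N^{\eta_0}+\Sigma_1+\Sigma_2)$, where
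$$\Sigma_1=\sum_{m\leq N^{2\eta_0}}\max_{N'\leq N/m}\Big|\sum_{n\leq N'}\psi(mn)\Big|,\qquad
\Sigma_2=\sup\Big|\sum_{\substack{n_1\leq N_1\\ n_2\leq N_2}}\alpha_1(n_1)\alpha_2(n_2)\psi(n_1n_2)\Big|.$$
The supremum is over $1$-bounded $\alpha_1,\alpha_2$ and over $N_1,N_2\geq N^{\eta_0}$ with $N_1N_2\leq 4N$.

In $\Sigma_1$ we use the trivial bound if $N'\leq N^{1-3\eta_0}$. Otherwise we apply~(\ref{power}) with $k=1$ to the polynomial $P(mx)$ and the length $N'$, which is legitimate if $c\leq\eta_0$.

For $\Sigma_2$, we choose $J$ to be a multiple of $J_0$ that is allowed in Proposition~\ref{delta} with $k=2$ and $\eta=\eta_0/2$. Let $c'$ be the corresponding exponent, and take $c\leq c'/10$. If $N_1N_2\leq N^{1-c'/(10d)}$ we use the trivial bound, and otherwise~(\ref{power}) applies. In every case we save a power of $N$ that depends only on $d,t,\ell$. Theorem~\ref{mtheo} follows. \qed

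\section{Proofs of Theorems~\ref{missing} and~\ref{gelfond}}

We begin with Theorem~\ref{gelfond}, where the major arcs play no role. Take $\ell=12$, and let $Q$ be the least power of $q$ with $Q^J>P(N)$. For $1\leq a<m$, the function $e(as_q(x)/m)$ agrees on $[0,Q^J)$ with the product function given by $g_j(u)=e(as_q(u)/m)$. Since $(q-1)a/m\notin\Z$, Gelfond's estimate~\cite{Ge} gives $\|\widehat g_j\|_\infty\ll Q^{-\lambda}$ for some $\lambda=\lambda(q,m)>0$. By~(\ref{ell1}) and Theorem~\ref{mtheo},
$$\sum_{n\leq N}w(n)\,e\big(as_q(P(n))/m\big)\ll N^{1-c_2}$$
for some $0<c_2<1/2$. Orthogonality and partial summation finish the proof. \qed

\bigskip

We turn to Theorem~\ref{missing}. Implied constants may now depend on $q$ and $P$. Let $\ell$ be big in terms of $d$, and take $J$ and $c$ from Theorem~\ref{mtheo}. Put $Q=q^{\lceil K/J\rceil}$, and let $N$ be the greatest integer with $P(N)<q^K$. Then $X\asymp q^K\asymp N^d$. Let $F$ be the indicator function of $\cC_K+X\Z$, which is a product function.

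Let $w$ be either the constant $1$, or the function equal to $\log n$ at primes and to $0$ elsewhere. In the second case Theorem~\ref{mtheo} holds with an extra error $O(N^{1/2}\log N)$. Put $\varrho=(|\cD|/q)^K$, and choose $c_1$ so that
$$dc_1<\min(c,d/\ell,1/2),\qquad 2c_1<\sigma/5.$$
Then $N^{1-c}$, $N/T$ and $N^{1/2}\log N$ are all $o(\varrho N)$.

Cut $(N/T,N]$ into intervals of length between $N/T^5$ and $2N/T^5$. Divide each interval into residue classes modulo $T$, keeping in the prime case only the classes coprime to $q$. Call the resulting sets \emph{cells}. We claim that for every cell $\Gamma$ and every reduced fraction $a/b\in\cF$,
\begin{equation}\label{cell}
\sum_{n\in\Gamma}w(n)\asymp|\Gamma|,\qquad\sum_{n\in\Gamma}w(n)\,e(aP(n)/b)\ll b^{-\sigma/5}|\Gamma|.
\end{equation}
For $w=1$ this follows from Lemma~\ref{weyl}, applied to the complete sum modulo $b$, since $(b,T)=1$ and $|\Gamma|\geq T^2$.

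For primes we use Gallagher's theorem~\cite{Ga}, in the form of~\cite[Lemma 4.3]{MV}. It provides an absolute constant $c_3>0$ with the following property. If $\exp(\sqrt{\log N})\leq R\leq N^{c_3}$ and $\mathcal{I}\subset[1,N]$ is an interval with $|\mathcal{I}|\geq N/R$, then
$$\sum_{r\leq R}\ \sum_{\substack{\chi \bmod r\\ \text{primitive}}}\Big|\sum_{p\in\mathcal{I}}\chi(p)\log p-1_{r=1}|\mathcal{I}|\Big|\ll|\mathcal{I}|\exp\Big(-c_3\frac{\log N}{\log R}\Big).$$
The implied constant is absolute, and the sum may have to omit one exceptional real character, whose conductor tends to infinity with $N$.

Take $R=T^5$. Real characters modulo $T$ have conductor at most $8q$, so none of them is exceptional. This gives the first part of~(\ref{cell}) when $\ell$ is big enough. For the second part, write $e(aP(n)/b)=\sum_{\chi \bmod b}c_\chi\chi(n)$ for $(n,b)=1$. Then
$$\varphi(b)^2c_\chi=\sum_{n_1,n_2 \bmod b}\bar\chi(n_1)\bar\chi(n_2)\,e(aP(n_1n_2)/b).$$
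By~(\ref{box}) and Lemma~\ref{weyl}, used on arbitrarily many periods, $c_\chi\ll(b/\varphi(b))^2b^{-\sigma/4}\ll b^{-\sigma/5}$. We detect the class modulo $T$ by characters as well. By Gallagher's theorem the sums over primes, for all characters modulo $bT$ together, have total modulus $O(|\mathcal{I}|)$; the exceptional character is bounded trivially. This proves~(\ref{cell}).

Now write
$$F^\sharp(x)=\sum_{\theta\in\cF}e(\theta\lfloor x/T\rfloor)B_\theta(x),\qquad B_\theta(x)=\E_zF(x+Tz)\,e\big(-\theta(z+\lfloor x/T\rfloor)\big).$$
Thus $B_0(x)$ is the density of $\cC_K+X\Z$ in a short progression starting at $x$. Let $\Pi(\theta)=|\widehat f(\theta)|/\widehat f(0)$. By~(\ref{factor}),
\begin{equation}\label{Btheta}
|B_\theta(x)|\leq\Pi(\theta)B_0(x)+O(T^{-4}).
\end{equation}
With $T=q^k$ we have $\Pi(\theta)=\prod_{0\leq i<6k}|\E_{u\in\cD}\,e(q^i\theta u)|$. Let $b(\theta)$ be the denominator of $\theta$. We claim that
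\begin{equation}\label{tail}
\sum_{\theta\in\cF\setminus\{0\}}b(\theta)^{-\sigma/5}\,\Pi(\theta)=o(1).
\end{equation}

For $B\leq T$, let $q^h$ be the least power of $q$ that is at least $B^2$. Keep only the first two groups of $h$ factors of $\Pi$. The Cauchy--Schwarz inequality and the large sieve give
$$\sum_{b(\theta)\leq B}\Pi(\theta)\leq 2(q/|\cD|)^h\ll B^{2c_1}.$$
Since $2c_1<\sigma/5$, the tail of the sum in~(\ref{tail}) is small uniformly in $K$. For fixed $\theta\neq 0$, the condition $\gcd(\cD-\cD)=1$ keeps every factor of $\Pi(\theta)$ bounded away from $1$, so $\Pi(\theta)\to 0$. This proves~(\ref{tail}).

On a cell, $P(n)$ stays in one class modulo $T$ and varies by $O(X/T^5)$. Hence $B_\theta(P(n))$ varies by $O(T^{-4})$. Moreover $e(\theta\lfloor P(n)/T\rfloor)$ is a constant times $e(aP(n)/b(\theta))$, for some $a$ coprime to $b(\theta)$. Combining Theorem~\ref{mtheo} with~(\ref{cell}), (\ref{Btheta}) and~(\ref{tail}), we obtain
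\begin{equation}\label{asymp}
\sum_{n:\,P(n)\in\cC_K}w(n)=(1+o(1))\sum_{n\leq N}w(n)B_0(P(n))+o(\varrho N).
\end{equation}

It remains to bound the main term from below. We have $B_0(x)=\beta(x)$ if $x \bmod T$ lies in $\cC_k$, and $B_0(x)=0$ otherwise. Here $\beta(x)$ is the proportion of $0\leq z<X/T^2$ for which $\lfloor x/T\rfloor+z$ lies in $\cC_{K-k}$ modulo $X/T$.

By Hensel's lemma, $P(n_0+q\Z_q)$ contains a neighbourhood of $P(n_0)$. Hence there are $\gg|\cD|^k$ classes $n \bmod T$ with $n\equiv n_0 \bmod q$ and $P(n) \bmod T\in\cC_k$. They are coprime to $q$ if $n_0$ is a unit. The function $\beta(P(n))$ varies by $O(T^{-4})$ on each of our intervals, and $P(n+1)-P(n)\ll N^{d-1}$. So by~(\ref{cell}), up to an error $O(N/T)$, the main term in~(\ref{asymp}) is
$$\gg\frac{|\cD|^k}{T}\sum_{n\leq N}\beta(P(n))\gg\frac{|\cD|^k}{T}\,N^{1-d}\sum_{0\leq x<q^K}\beta(x).$$
Each element of $\cC_{K-k}$ that is at least $X/T^2$ contributes $T$ to the last sum. Since $X/T^2\ll q^{K-2k}$, this applies to all but $o(|\cD|^{K-k})$ elements. The main term is therefore $\gg N^{1-d}|\cD|^K\asymp\varrho N$. As $N\asymp q^{K/d}$ and $\log N\asymp K$, both assertions of Theorem~\ref{missing} follow. \qed

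\end{document}
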